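# Stochastic weakly convex optimization below ε⁻⁴: the rate is d^{1/4} ε^{-7/2}

Claude

*Autonomous unpublished manuscript*

**Abstract.** The smoothing method of Deng and Gao, like the stochastic subgradient method, uses O(ε⁻⁴) stochastic gradients to find an ε-stationary point of an expectation of nonsmooth weakly convex functions. For Lipschitz samples on ℝᵈ we reduce this to Õ(d^{1/4}ε^{-7/2}) when d ≤ ε⁻², without a smoothing oracle. We prove a matching lower bound: for every d ≥ log⁴(1/ε), the complexity is min{d^{1/4}ε^{-7/2}, ε⁻⁴} up to a factor ε^{o(1)}. Any noise moment of order above two gives an exponent below 4, and we show that bounded variance alone does not.

## 1. Problem and results

### Setting

We minimize
$$\phi(x)=f(x)+r(x),\qquad f(x)=\mathbb E F(x,\xi),\qquad x\in\mathbb R^d .$$
Here $r$ is a known proper closed convex function with domain $\mathcal X$, and $f$ is continuous on the closure of $\mathcal X$. We are given $x_0\in\mathcal X$ with $\phi(x_0)-\inf\phi\le\Delta$.

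The oracle holds independent samples $\xi_1,\xi_2,\dots$. A call $(i,x)$ with $x\in\mathcal X$ returns $F(x,\xi_i)$ and a subgradient $g(x,\xi_i)$. Write $\bar g(x)=\mathbb E g(x,\xi)$. We assume the following for all $x,y\in\mathcal X$.

* **(A1)** $F(x,\xi)\ge F(y,\xi)+\langle g(y,\xi),x-y\rangle-\frac\rho2|x-y|^2$.
* **(A2)** $\mathbb E|g(x,\xi)-\bar g(x)|^2\le\sigma^2$.
* **(A3)** $\|g(x,\xi)-g(y,\xi)\|_{L^p}\le G$, for some $p\in[2,\infty]$.

Condition (A3) requires no continuity of $g$. If $|g|\le M$, it holds with $p=\infty$ and $G=2M$.

Stationarity is measured by the norm of the gradient of the Moreau envelope:
$$\mathcal S(x)=2\rho|x-x^+|,\qquad x^+=\arg\min_u\{\phi(u)+\rho|u-x|^2\}.$$
If $\mathcal S(x)\le\varepsilon$, then $x$ is $(\varepsilon/2\rho,\varepsilon)$-stationary in the sense of [1].

### Best previous results

* Davis and Drusvyatskiy [2] proved the bound $O(\rho M^2\Delta\varepsilon^{-4})$ when $\mathbb E|g|^2\le M^2$.
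* Deng and Gao [1] smooth each sample and use $O(\varepsilon^{-3}+\sigma^2\varepsilon^{-4})$ stochastic gradients. Minibatching reduces their iteration count, but not this total.
* Arjevani et al. [3] proved an $\Omega(\varepsilon^{-4})$ lower bound for smooth objectives with bounded-variance oracles. Li and Pan [4] proved it for weakly convex objectives with exact subgradients; see also [5]. These constructions use dimension polynomial in $1/\varepsilon$.
* Variance reduction gives $O(\varepsilon^{-3})$ under mean-square smoothness [6]. That condition generally fails for nonsmooth samples. Applied to a smoothing with gradient Lipschitz constant $\varepsilon^{-2}$, the bound becomes $\varepsilon^{-5}$.
* Faster low-dimensional methods are known for exact oracles [5, 7].

I know of no earlier stochastic bound for this class of the form $\mathrm{poly}(d)\,\varepsilon^{-c}$ with a constant $c<4$.

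### New results

**Theorem 1.** Assume (A1)–(A3) and $0<\varepsilon\le\min\{G,\rho\Delta/G\}$. Put $K_\varepsilon=\sqrt d\,(G/\varepsilon)^{p/(p-1)}$. There is an algorithm whose output satisfies $\mathbb E\,\mathcal S(\hat x)\le\varepsilon$ after
$$\widetilde O\left(\frac{\sigma^2}{\varepsilon^2}+\frac{\rho\Delta}{\varepsilon^2}\Big(K_\varepsilon+\frac\sigma\varepsilon\sqrt{K_\varepsilon}\Big)\right)$$
calls. It uses only subgradients and queries each sample at most twice. For $p=\infty$ the bound is
$$\widetilde O\left(\frac{d^{1/4}\rho\Delta\,\sigma\sqrt G}{\varepsilon^{7/2}}+\frac{\sqrt d\,\rho\Delta G}{\varepsilon^3}+\frac{\sigma^2}{\varepsilon^2}\right).$$

The next statement is the direct improvement of the stochastic complexity theorem of [1].

**Corollary 2.** Let $f_\eta=\mathbb E f_\eta(\cdot,\xi)$, $0<\eta\le\theta$, be a smoothing as in [1], valid within a fixed distance $a>0$ of $\mathcal X$. That is:

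* each $f_\eta(\cdot,\xi)$ is differentiable and $\rho$-weakly convex;
* $f_\eta\le f\le f_\eta+R\eta$;
* $\nabla f_\eta=\mathbb E\nabla f_\eta(\cdot,\xi)$ is $(B+L/\eta)$-Lipschitz.

Suppose the gradient noise is bounded in $L^p$ for some $p>2$, uniformly in $x$ and $\eta$. Then $\mathbb E\,\mathcal S(\hat x)=O(\varepsilon)$ is attained with
$$\widetilde O\Big(d^{1/4}\varepsilon^{-\frac72-\frac1{2(p-1)}}+\sqrt d\,\varepsilon^{-3-\frac1{p-1}}\Big)$$
stochastic gradients. Both exponents of $1/\varepsilon$ are less than 4.

**Theorem 3.** Consider instances satisfying (A1) with $\rho=\Delta=1$, where $r$ is the indicator of a compact convex set. Let $Q(d,\varepsilon)$ be the least number of calls with which a randomized algorithm can guarantee $\mathbb E\,\mathcal S(\hat x)\le\varepsilon$. Function values and unlimited sample reuse are allowed. As $\varepsilon\to0$, the following hold uniformly in $d\ge\log^4(1/\varepsilon)$.

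(a) For the class with $|g|\le1$,
$$Q(d,\varepsilon)=\varepsilon^{o(1)}\min\{d^{1/4}\varepsilon^{-7/2},\ \varepsilon^{-4}\}.$$

(b) For the class with only $\mathbb E|g(x,\xi)|^2\le1$, we have $Q(d,\varepsilon)=\varepsilon^{-4+o(1)}$.

Thus both the dimension factor and a noise condition stronger than bounded variance are necessary.

**Scope.** These are oracle complexity results. Each inner step computes the mean of an explicit log-concave density, which costs more than a proximal step. The deterministic $\varepsilon^{-3}$ bound of [1] is not improved here.

**Idea.** Subgradient differences at nearby points need not be small in norm. However, weak convexity of each sample bounds their projections by nonnegative Bregman errors, and a regret bound controls the expectations of those errors. This yields variance reduction in $L^1$, which suffices at the price of a factor $\sqrt d$ in the batch sizes.

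Throughout, $C$ and $c$ denote positive absolute constants.

## 2. Regret and concentration relative to an $L^1$ term

Regret bounds of order $\sqrt d$ related to Lemma 4 are known in online inverse optimization and small-loss online learning [8, 9, 10]. We give a direct proof of the composite version that we need.

**Lemma 4.** Let $h$ be proper, closed and convex, with domain in the unit ball of $\mathbb R^d$, and let $\alpha\in(0,1]$. There is a rule choosing $w_i\in\operatorname{dom}h$ from $X_1,\dots,X_{i-1}$ such that, whenever all $|X_i|\le\tau$, every $u\in\operatorname{dom}h$ satisfies
$$\sum_{i=1}^N\big[h(w_i)-h(u)+\langle X_i,w_i-u\rangle\big]\le\alpha\sum_{i=1}^N|\langle X_i,w_i-u\rangle|+\frac{C\tau\sqrt d\log(N+1)}\alpha .$$

*Proof.* Scale so that $\tau=1$. Put $\eta=c\alpha\sqrt d$ and
$$\psi_i(v)=\langle X_i,w_i-v\rangle-\alpha|\langle X_i,w_i-v\rangle|.$$
This function is concave and 2-Lipschitz. Using Lebesgue measure on the affine hull of $\operatorname{dom}h$, define
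$$I(k,i)=\int\exp\Big(-\tfrac d2|v|^2-\eta kh(v)+\eta\sum_{l\le i}\psi_l(v)\Big)dv .$$
Let $q_i$ be the probability density proportional to the integrand of $I(i+1,i-1)$, and let $w_i$ be its mean.

Under $q_i$, the variable $Y=\langle X_i,w_i-v\rangle$ is centered and log-concave. We use two classical facts [11].

* Brascamp–Lieb: a density $e^{-V}$ with $V$ $d$-strongly convex has covariance at most $\mathrm{Id}/d$. Hence $m:=\mathbb E|Y|\le d^{-1/2}$.
* Borell: a log-concave variable satisfies $\|Y\|_{L^k}\le Ck\,\mathbb E|Y|$ for all $k\ge1$.

Since $|\psi_i|\le2|Y|$ and $\eta m\le c\alpha$, for small enough $c$ we get
$$\frac{I(i+1,i)}{I(i+1,i-1)}=\mathbb E_{q_i}e^{\eta\psi_i}\le1-\alpha\eta m+\sum_{k\ge2}(C\eta m)^k\le1 .$$
Jensen's inequality gives $I(i,i-1)/I(i+1,i-1)=\mathbb E_{q_i}e^{\eta h}\ge e^{\eta h(w_i)}$. Multiplying over $i$,
$$I(N+1,N)\le e^{-\eta\sum_ih(w_i)}I(1,0).$$

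For a lower bound, substitute $v=(Nu+v')/(N+1)$ with $v'\in\operatorname{dom}h$. Then $(N+1)h(v)\le Nh(u)+h(v')$, $\sum_i\psi_i(v)\ge\sum_i\psi_i(u)-4$, and $|v|^2\le1+|v'|^2$. Hence
$$I(N+1,N)\ge(N+1)^{-d}\,e^{-d/2-4\eta-\eta Nh(u)+\eta\sum_i\psi_i(u)}\,I(1,0).$$
Compare the two bounds, take logarithms, and divide by $\eta$. ∎

In the next two lemmas, $X_1,\dots,X_N$ is an adapted random sequence in $\mathbb R^d$ with $|X_i|\le\tau$. We write $\mathbb E_i$ for expectation given the past before step $i$. In $\mathbb E_i|\langle X_i,a\rangle|$, the vector $a$ is held fixed.

**Lemma 5.**
$$\mathbb E\sup_{|a|\le1}\sum_i\big(|\langle X_i,a\rangle|-6\,\mathbb E_i|\langle X_i,a\rangle|\big)\le C\tau\sqrt d\log(N+1).$$

*Proof.* Take $\tau=1$. At step $i$, draw a conditionally independent copy $X_i'$ of $X_i$ that does not affect the original process. By Jensen's inequality and integration over level sets, the left side is at most $\int_0^1\mathbb EV_\gamma\,d\gamma$, where
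$$V_\gamma=\sup_{|a|\le1}\sum_i\big(\mathbf 1\{|\langle X_i,a\rangle|>\gamma\}-2\cdot\mathbf 1\{|\langle X'_i,a\rangle|>\gamma/3\}\big).$$

Let $(a_i)$ be predictable in the enlarged filtration. Set $I_i=\mathbf 1\{|\langle X_i,a_i\rangle|>2\gamma/3\}$, and define $I_i'$ likewise from $X_i'$. These indicators are conditionally independent and identically distributed. Since $e^{1/3}+e^{-2/3}<2$, we have $\mathbb E_ie^{(I_i-2I_i')/3}\le1$. For any finite family $\mathcal F$ of predictable sequences, it follows that
$$\mathbb E\max_{\mathcal F}\sum_i(I_i-2I_i')\le3\log|\mathcal F|.$$

Call step $i$ *bad* for $a$ if $|\langle X_i,a-a_i\rangle|$ or $|\langle X'_i,a-a_i\rangle|$ exceeds $\gamma/3$. The $i$-th summand of $V_\gamma$ is at most $I_i-2I_i'+3\cdot\mathbf 1\{i\text{ is bad}\}$. We use two families.

1. Take the constant sequences from a $\gamma/3$-net of size at most $(9/\gamma)^d$. For every $a$, one of them has no bad steps.
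2. Take perceptron sequences, in the spirit of the experts construction of [12]. Start at $a_1=0$. At no more than $9/\gamma^2$ prescribed steps, add a prescribed one of $\pm\frac\gamma3X_i,\ \pm\frac\gamma3X'_i$. There are at most $(4N+1)^{9/\gamma^2}$ such sequences. At a bad step, one of the four moves decreases $|a-a_i|^2$ by at least $\gamma^2/9$. So for every $a$, some sequence has at most $9/\gamma^2$ bad steps.

Consequently $\mathbb EV_\gamma\le C\min\{N,\ d\log(9/\gamma),\ \gamma^{-2}\log(N+1)\}$. Integrate, using the first bound for $\gamma<1/N$, the second for $1/N\le\gamma\le d^{-1/2}$, and the third otherwise. ∎

**Lemma 6.** For $\alpha\in(0,1]$ there is a random variable $\zeta\ge0$ with $\mathbb E\zeta\le C\tau\sqrt d\log(N+1)/\alpha$ such that, simultaneously for all $|a|\le2$,
$$\Big|\sum_i\langle X_i-\mathbb E_iX_i,a\rangle\Big|+\frac\alpha{13}\sum_i|\langle X_i,a\rangle|\le\alpha\sum_i\mathbb E_i|\langle X_i,a\rangle|+\zeta .$$

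*Proof.* By homogeneity it suffices to treat $|a|\le1$. Put $\beta=\alpha/13$ and $Y_i=X_i-\mathbb E_iX_i$. We use an auxiliary online sequence, as in [13].

Run Lemma 4 on the unit ball with parameter $\beta/4$. Feed it a subgradient at $w_i$ of the convex function $w\mapsto-\langle Y_i,w\rangle+\frac\beta2|\langle Y_i,w\rangle|$. This subgradient is $Y_i$ times a scalar of absolute value at most 2. After applying convexity and the triangle inequality, the terms $|\langle Y_i,w_i\rangle|$ cancel, leaving
$$\zeta_1:=\sup_{|a|\le1}\sum_i\big(\langle Y_i,a\rangle-\beta|\langle Y_i,a\rangle|\big)\le\sum_i\langle Y_i,w_i\rangle+\frac{C\tau\sqrt d\log(N+1)}\beta .$$
The sum on the right has mean zero.

By symmetry in $a$, the left side of the lemma is at most
$$2\beta\sum_i|\langle X_i,a\rangle|+\beta\sum_i\mathbb E_i|\langle X_i,a\rangle|+\zeta_1 .$$
Take $\zeta=\zeta_1+2\beta\zeta_2$, where $\zeta_2$ is the supremum in Lemma 5. ∎

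## 3. Proof of Theorem 1

Measure lengths in units of $\varepsilon/(C_*\rho)$ and function values in units of $\varepsilon^2/(C_*^2\rho)$. Here $C_*\ge1$ is an absolute constant fixed at the end. In these units $\rho=1$ and $1\le G\le\Delta$, and we must show $\mathbb E\,\mathcal S(\hat x)\le C_*$.

### 3.1 The algorithm

Put $K=\sqrt d\,G^{p/(p-1)}$. Let $J$ and $N$ be the least positive integers with
$$4^JK\ge\sigma^2,\qquad N\ge JK\log(1+J^24^JN).$$
Set $T=\lceil\Delta\rceil$, $\alpha=1/4000$ and $\tau=G(JG)^{1/(p-1)}$. For $0\le j<J$, set
$$b_j=J^24^jN,\qquad\alpha_j=\frac{\alpha}{4^jJ},\qquad k_j=3\cdot2^j .$$
Since $\tau\sqrt d\le JK$ and $N\ge K$,
$$\frac{\tau\sqrt d\log(N+1)}N\le1,\qquad\frac{\tau\sqrt d\log(b_j+1)}{\alpha_jb_j}\le\frac1{\alpha J},\qquad\frac{\sigma^2}{4^JN}\le1.\tag{1}$$

Let $\operatorname{clip}z=z\min\{1,\tau/|z|\}$. Suppose $Z=g(y,\xi)-g(y',\xi)$, with $\xi$ independent of $(y,y')$. Then (A3) gives
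$$\mathbb E|Z-\operatorname{clip}Z|\le G^p/\tau^{p-1}=1/J.\tag{2}$$
For $p=\infty$, clipping has no effect.

Stage $t$ has a center $x_t$ and produces points $w_{t,1},\dots,w_{t,N}$ in $B_t=\{u\in\mathcal X:|u-x_t|\le1\}$. Let $\mu_t$ be the uniform distribution on these points, and let $x_{t+1}$ be their mean. The stage also produces an estimate $c_t$ of $v_t=\mathbb E_{y\sim\mu_t}\bar g(y)$. Every draw below is fresh.

**Points.** At stage 0, all points equal $x_0$. At stage $t\ge1$, run Lemma 4, translated to $x_t$, with parameter $\alpha/13$ and $h=r+\langle c_{t-1},\cdot\rangle$ restricted to $B_t$. After it selects $w_{t,i}$, draw $y\sim\mu_{t-1}$ and $\xi$, and feed it
$$X_i=\operatorname{clip}\big(g(w_{t,i},\xi)-g(y,\xi)\big).$$

**Estimates.** These use nested variance reduction (compare [6, 14]).

* If $2^J$ divides $t$, call $t$ a *root*. Let $c_t$ be the average of $g(w_{t,i},\xi)$ over $4^J$ samples for each $i$.
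* Otherwise $t$ is an odd multiple of $2^j$ for some $j<J$. Its *level* is $j$ and its *parent* is $t'=t-2^j$. Let $c_t-c_{t'}$ be the average of $b_j$ copies of $\operatorname{clip}(g(y,\xi)-g(y',\xi))$, with $y\sim\mu_t$ and $y'\sim\mu_{t'}$.

**Output.** Return $x_t$ with $t$ uniform in $\{1,\dots,T\}$.

The points cost $2NT$ calls. Level $j$ costs at most $2b_jT/2^j$ calls, and the roots cost at most $(1+T/2^J)4^JN$. The total is $O(TJ^22^JN+4^JN)$. Since $N=\widetilde O(K)$ and $4^J\le4+4\sigma^2/K$, this is $\widetilde O(\Delta(K+\sigma\sqrt K)+\sigma^2)$, as claimed.

### 3.2 Bregman errors

By (A1),
$$D(u,y;\xi):=F(u,\xi)-F(y,\xi)-\langle g(y,\xi),u-y\rangle+\tfrac12|u-y|^2\ge0 .$$
Let $Z=g(y,\xi)-g(y',\xi)$. Suppressing $\xi$, direct expansion gives
$$D(u,y')-D(u,y)-D(u',y')+D(u',y)=\langle Z+y-y',u-u'\rangle .$$
Therefore
$$|\langle Z,u-u'\rangle|\le D(u,y)+D(u,y')+D(u',y)+D(u',y')+|y-y'|\,|u-u'|.\tag{3}$$
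The same bound holds with $\operatorname{clip}Z$ in place of $Z$.

Define
$$D_t(u)=\mathbb E_{y\sim\mu_t,\,\xi}D(u,y;\xi),\qquad U_t(u)=\phi(u)-\min_{B_t}\phi,$$
$$A_t=\frac1N\sum_iU_t(w_{t,i}),\qquad\delta_t=U_t(x_t),$$
$$\Gamma_t=A_t+\sup_{u\in B_t}\big[D_t(u)-2U_t(u)\big],\qquad\Theta_t=\Gamma_t+2\delta_t+1 .$$
These quantities are finite. Evaluating the supremum at a minimizer of $\phi$ on $B_t$ shows $\Gamma_t\ge A_t\ge0$. Weak convexity then gives
$$\phi(x_{t+1})-\phi(x_t)\le A_t-\delta_t+\tfrac12\le\Gamma_t-\delta_t+\tfrac12.\tag{4}$$

The next lemma bounds the errors of an old stage at new points.

**Lemma 7.** Put $R_t(k)=k^2+(k+2)\sum_{l=\max(0,t-k)}^{t-1}\Theta_l$. If $0\le s<t$, $k\ge t-s+1$ is an integer, and $u\in B_t$, then
$$D_s(u)\le2U_t(u)+R_t(k).$$

*Proof.* Let $H(u)=2(\phi(u)-\phi(x_s))-D_s(u)+|u-x_s|^2$. Up to an affine function it equals $f+2r+\frac12|\cdot|^2$, so it is convex on $\mathcal X$. Also $H(x_s)\le0$, and $H\ge-\Theta_s$ on $B_s$.

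Since $|u-x_s|\le k$, the point $x_s+(u-x_s)/k$ lies in $B_s$. Convexity gives $H(u)\ge-k\Theta_s$. Thus
$$D_s(u)\le2(\phi(u)-\phi(x_s))+k^2+k\Theta_s .$$
By (4), $\phi(u)-\phi(x_s)\le U_t(u)+\phi(x_t)-\phi(x_s)\le U_t(u)+\sum_{l=s}^{t-1}\Theta_l$. ∎

Since $\Theta_l\ge1$, for $k\ge2$ we also have
$$\sum_{t=1}^TR_t(k)\le3k^2\sum_{l=0}^{T-1}\Theta_l.\tag{5}$$

### 3.3 One stage

Fix $t\ge1$ and write $w_i=w_{t,i}$. For $u\in B_t$ put
$$L(u)=\frac1N\sum_i\big[\langle\bar g(w_i),w_i-u\rangle+r(w_i)-r(u)\big].$$
The definition of $D_t$ and the bound $|u-w_i|\le2$ give
$$L(u)\ge D_t(u)+A_t-U_t(u)-2.\tag{6}$$
By (2), up to a vector of norm at most 1,
$$\bar g(w_i)=c_{t-1}+X_i+(\mathbb E_iX_i-X_i)+(v_{t-1}-c_{t-1}).$$
We bound the contributions of these four terms to $L(u)$. All remainders denoted by $\zeta$ are nonnegative and do not depend on $u$.

**The first three terms, together with $r$.** Apply Lemma 4. Then apply Lemma 6 in $\mathbb R^{d+1}$ to the vectors $(X_i,\langle X_i,w_i-x_t\rangle)$, with $a=(x_t-u,1)$. By (1), the contribution is at most
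$$\frac\alpha N\sum_i\mathbb E_i|\langle X_i,w_i-u\rangle|+\zeta,\qquad\mathbb E\zeta\le C .$$
Now use (3), Lemma 7, and $D(w_i,w_i;\xi)=0$. Points of $B_t$ and $B_{t-1}$ are at distance at most 3. The contribution is therefore at most
$$\alpha\big[D_t(u)+2U_t(u)+2A_t+3R_t(3)\big]+\zeta.\tag{7}$$

**The last term.** Its contribution is $\langle v_{t-1}-c_{t-1},x_{t+1}-u\rangle$. Follow parents from $t-1$ to a root. This expresses $v_{t-1}-c_{t-1}$ as the error at the root plus at most one increment error of each level. The root error has expected norm at most 1, by (A2) and (1).

Consider an increment from $s'$ to $s$, of level $j$. Let $Z=g(y,\xi)-g(y',\xi)$ with $y\sim\mu_s$ and $y'\sim\mu_{s'}$. By Lemma 6, (1) and (2), its error $e_s$ satisfies
$$|\langle e_s,a\rangle|\le\alpha_j\,\mathbb E_Z|\langle Z,a\rangle|+\zeta^{(s)}\quad\text{for all }|a|\le2,\qquad\mathbb E\zeta^{(s)}\le C/J .$$
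Because this holds for all $a$ at once, we may take $a=x_{t+1}-u=\frac1N\sum_i(w_i-u)$, even though this vector depends on $e_s$.

We have $s\le t-1<s+2^j$, so $t-s'+1\le k_j$. Also $|y-y'|\le k_j$. Hence (3) and Lemma 7 give
$$\mathbb E_Z|\langle Z,x_{t+1}-u\rangle|\le4U_t(u)+4A_t+5R_t(k_j).\tag{8}$$

**Combination.** Since $2\alpha+4\sum_j\alpha_j\le1/3$, inequalities (6)–(8) imply, for every $u\in B_t$,
$$D_t(u)+A_t-U_t(u)\le\tfrac13\big[D_t(u)+A_t+U_t(u)\big]+W_t,$$
where
$$W_t=\zeta_t+3\alpha R_t(3)+5\sum_{j<J}\alpha_jR_t(k_j),\qquad\mathbb E\zeta_t\le C .$$
Rearranging and taking the supremum over $u$ gives $\Gamma_t\le\frac32W_t$.

### 3.4 Summation

By (5), and because $\frac32(81+135)\alpha<0.1$,
$$\sum_{t=1}^T\Gamma_t\le\frac32\sum_{t=1}^T\zeta_t+0.1\sum_{t=0}^{T}\Theta_t .$$
Summing (4) gives $\sum_{t=1}^T\delta_t\le\Delta+T/2+\sum_{t=1}^T\Gamma_t$. Hence $\sum_{t=1}^T\Theta_t\le3\sum_{t=1}^T\Gamma_t+2\Delta+2T$, and so
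$$0.7\sum_{t=1}^T\Theta_t\le4.5\sum_{t=1}^T\zeta_t+0.3\,\Theta_0+2\Delta+2T .$$
On $B_0$ we have $D_0(u)\le\mathbb E[D(u,x_0;\xi)+D(x_0,u;\xi)]\le G+1$. Also $A_0=\delta_0\le\Delta$. Thus $\Theta_0\le6\Delta$, and
$$\frac1T\sum_{t=1}^T\mathbb E\delta_t\le C .$$

It remains to relate $\delta_t$ to stationarity. Let $s=|x_t^+-x_t|$, and suppose $s>1$. The function $\phi+|\cdot-x_t|^2$ is 1-strongly convex, so it decreases by at least $s^2/2$ from $x_t$ to $x_t^+$. By convexity it decreases by at least $s/2$ over the first unit of that segment. Hence $\delta_t\ge s/2$.

In all cases, then, $\mathcal S(x_t)=2s\le2+4\delta_t$. This gives $\mathbb E\,\mathcal S(\hat x)\le C_*$ for an absolute constant $C_*$. ∎

### Proof of Corollary 2

Apply Theorem 1 to $f_\eta+r$ with $\eta=\varepsilon^2$. The proof uses (A3) only for points at normalized distance at most $3\cdot2^J$. In the original units this distance is $O(\sqrt\varepsilon)$. So it suffices to verify (A3) for $|x-y|\le1$, uniformly in $\eta$.

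The function $f_\eta-f_\theta$ is bounded by $R\theta$ in absolute value. It is $\lambda$-weakly convex with $\lambda=\rho+B+L/\theta$. Moving a distance $a$ along its gradient shows that this gradient has norm at most $2R\theta/a+\lambda a/2$ on $\mathcal X$. The Lipschitz continuity of $\nabla f_\theta$ and the noise bound now give (A3).

Finally, the proximal objectives for $f+r$ and $f_\eta+r$ are $\rho$-strongly convex, and their difference lies in $[0,R\eta]$. Their minimizers are therefore within $\sqrt{R\eta/\rho}=O(\varepsilon)$ of each other. ∎

## 4. Proof of Theorem 3

The upper bounds follow from Theorem 1 and [2], since $\sqrt d\,\varepsilon^{-3}\le d^{1/4}\varepsilon^{-7/2}$ for $d\le\varepsilon^{-2}$.

For the lower bounds we use hidden random directions, as in [3, 15], and weakly biased signs, as in [16]. The algorithm will have to learn many random *keys*, each at a cost of about $\varepsilon^{-2}$ calls. A recursive construction enforces this in polylogarithmic dimension.

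Notation is reset in this section. For small $\varepsilon$, put
$$\Lambda=\log\frac1\varepsilon,\quad G=\frac1{\varepsilon\Lambda},\quad m=\lceil\Lambda^2\rceil,\quad n=\min\{\lfloor d/2\rfloor,\lfloor G^2\rfloor\},\quad\ell=\Big(\frac{\Lambda G}{\sqrt n}\Big)^{1/2}.$$
Then $n\ge\Lambda^2$ and $\sqrt\Lambda\le\ell\le\sqrt G$. Call a probability *negligible* if it is at most $\mathrm{poly}(1/\varepsilon)e^{-c\Lambda^2}$.

The variables are:

* $y\in\mathbb R^n$, with $|y|\le R$;
* $t\in\mathbb R^m$, with $|t|\le\ell$;
* several *memory blocks* in $\mathbb R^m$, each restricted to a ball about 0.

Unused coordinates are fixed at 0, and $x_0=0$. A block is *balanced* for a function at a point if its partial gradient plus some normal vector of its ball has norm at most $1/2$.

Fix a smooth nondecreasing function $\kappa$ that equals 0 on $(-\infty,0]$, equals 1 on $[1,\infty)$, and lies strictly between these values on $(0,1)$.

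We choose absolute constants in the following order. First $c_0\le1$ is small in terms of $\kappa$, and $A=1+6/c_0^2$. Next $M$ is a large multiple of $A$, and $R$ is a large multiple of $M$. Finally,
$$C_0=12M,\qquad C_3=10(C_0+2),\qquad C_2=20C_3R,\qquad C_1=10(C_2+1).$$

### 4.1 The deterministic part

We build a tree. Each leaf $b$ has a key $u_b\in\{\pm n^{-1/2}\}^n$ and an *address* $a_b\in\mathbb R^m$. The address is 0 until it is assigned.

A *module of scale $h$* consists of a smooth function $\Phi$ and a smooth *flag* $\gamma$ with values in $[0,1]$. They must satisfy the following on the domain.

* **(M1)** $|\Phi|\le Ah^2$, $|\nabla\Phi|\le Ah$, $|\nabla\gamma|\le1/h$, and $\|\nabla^2\gamma\|\le1/h^2$.
* **(M2)** Let $\Psi=\Phi-\lambda\gamma$ with $0\le\lambda\le12h^2$. If all memory blocks are balanced for $\Psi$ at $x$ and $\gamma(x)<1$, then some leaf $b$ satisfies
$$\langle u_b,y\rangle<0.9R,\qquad|\nabla_y\Psi(x)|\le C_0,\qquad\nabla_t\Psi(x)=-C_1a_b .$$

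A single leaf is a module of scale $M$ with no memory blocks: take $\Phi=0$ and $\gamma=\kappa(10\langle u_b,y\rangle/R-8)$.

**Composition.** Let $(\Phi_k,\gamma_k)$, $1\le k\le K$, be modules of scale $h\ge M$ on the *same* variables. Put $s=Mh$. Add memory blocks $w_1,\dots,w_K$ with $|w_k|\le6s$, and choose unit vectors $U_k\in\mathbb R^m$. Define
$$\omega_k=\frac{\langle U_k,w_k\rangle}s,\qquad\pi_k=\kappa(\omega_k-2),\qquad\theta_k=\sum_e\kappa(1-5|\pi-e|^2),$$
where the sum is over all $e\in\{0,1\}^K$ whose first zero is at position $k$. With $S(\omega)=\int_0^\omega\kappa(z-1)\,dz$, set
$$\Phi'=\sum_k\theta_k\big[\Phi_k-h^2(\omega_k+6)\gamma_k\big]-s^2\sum_kS(\omega_k),\qquad\gamma'=\kappa\Big(\frac2K\sum_k\pi_k-1\Big).$$

**Lemma 8.** The pair $(\Phi',\gamma')$ is a module of scale $h'=c_0M\sqrt K\,h\ge2h$. It satisfies (M1) with $A-1$ in place of $A$. Moreover, $\|\nabla^2\Phi'\|\le\max_k\|\nabla^2\Phi_k\|+C$.

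*Proof.* The bumps indexed by different $e$ have disjoint supports. Their first and second derivatives in $w$ have norms at most $C/s$ and $C/s^2$, independently of $K$.

Each square bracket has absolute value at most $(A+12)h^2$, gradient norm at most $(A+13)h$, and Hessian norm at most $\|\nabla^2\Phi_k\|+14$. For large $M$, the product rule gives the claimed Hessian bound, together with
$$|\Phi'|\le6Ks^2,\qquad|\nabla\Phi'|\le3s\sqrt K .$$
Also $|\nabla\gamma'|\le C/(s\sqrt K)$ and $\|\nabla^2\gamma'\|\le C/(Ks^2)$, with $C$ depending only on $\kappa$. This proves (M1).

For (M2), let $\Psi'=\Phi'-\lambda\gamma'$. Its gradient in block $k$ is $s^{-1}(\partial_{\omega_k}\Psi')U_k$. If $\omega_k\le3$, every nonzero normal vector makes an angle of at least $60^\circ$ with $U_k$. Hence
$$\omega_k\le3\ \text{ and }\ \partial_{\omega_k}\Psi'\le-s\quad\Longrightarrow\quad\text{block }k\text{ is not balanced}.\tag{9}$$

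If $\omega_k\in[2,3]$, then $\partial_{\omega_k}\Psi'\le-s^2+C(A+12)h^2\le-s$. So when all memory blocks are balanced, $\pi$ is locally a constant binary vector. If also $\gamma'<1$, let $k$ be its first zero. Locally,
$$\Psi'=\Phi_k-h^2(\omega_k+6)\gamma_k-s^2\sum_lS(\omega_l)+\text{const}.$$
If $\gamma_k=1$, then $\partial_{\omega_k}\Psi'\le-h^2\le-s$, contradicting (9). Thus $\gamma_k<1$. Apply (M2) for child $k$, with multiplier $h^2(\omega_k+6)\in[0,12h^2]$. ∎

**The tree.** We proceed in three steps.

1. Starting from each leaf, compose with $K=1$ until the scale $h_1$ first satisfies $h_1^2\ge C_1^2\ell$. This takes $O(\Lambda)$ steps, and $h_1^2=\Theta(\ell)$.
2. Assign the leaf a unit address $a_b$, and add $-C_1\langle a_b,t\rangle$ to $\Phi$. The slack in Lemma 8 preserves (M1), and (M2) holds with the new address.
3. Compose with $K=\lceil\Lambda\rceil$ for $I$ levels, where $I$ is maximal subject to the final scale being at most $G$.

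Nodes at the same level share their memory blocks, but each has its own vectors $U_k$.

The final squared scale is $h_1^2(c_0^2M^2K)^I$. Hence $1\le I=O(\Lambda/\log\Lambda)$, and the number of leaves is
$$T=K^I=\varepsilon^{o(1)}G^2/\ell.\tag{10}$$
The variable $t$ and the memory blocks use $m\cdot O(\Lambda+IK)=o(\Lambda^4)$ coordinates, so everything fits in $\mathbb R^d$. Let $(\Phi,\gamma)$ be the root module. By Lemma 8, $\|\nabla^2\Phi\|=O(\Lambda)$.

Choose the addresses with pairwise inner products at most $0.1$. A random choice succeeds, because $T^2e^{-m/200}<1$. Then, on the domain,
$$\langle a_b,t\rangle+\langle a_{b'},t\rangle\le1.5\,\ell\qquad(b\ne b').\tag{11}$$

### 4.2 The noise for part (a)

A sample consists of independent vectors $z_b$, one for each leaf. The coordinates of $z_b$ are independent and take the values $\pm G/\sqrt n$, with $\mathbb Ez_b=-C_3u_b$. By Hoeffding's inequality and the choice of $\ell$, for each fixed $|y|\le R$,
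$$\Pr\big(|\langle z_b,y\rangle|\ge0.004\,\ell^2\big)\ \text{ is negligible}.\tag{12}$$

Put $z_0=0$ and
$$q_b(t)=(0.9\ell-\langle a_b,t\rangle)_+^2,\qquad q_0(t)=\sum_b(\langle a_b,t\rangle-0.9\ell)_+^2 .$$
Define
$$F(x,\xi)=\Phi(x)+\max_j\{\langle z_j,y\rangle-q_j(t)\},$$
where $j$ ranges over 0 and the leaves. The subgradient $g$ uses the first maximizing branch.

By (11), at most one term of $q_0$ is nonzero. Hence, on the domain, every $\nabla q_j$ is 2-Lipschitz and $|\nabla q_j|^2=4q_j$. For every $t$, some $q_j(t)$ is zero. It follows that (A1) holds with a modulus $1\le\rho_0=O(\Lambda)$, that $|g|=O(G)$, and that the initial gap is $O(G^2)$.

**Lemma 9.** If $\operatorname{dist}(0,\partial\phi(x))\le1/2$, then $\gamma(x)=1$.

*Proof.* The sample space is finite. So every subgradient of the expected maximum has $(y,t)$-components $(\mathbb Ez_j,-\mathbb E\nabla q_j)$, where $j$ is a possibly randomized maximizing index. Take the one that occurs in a subgradient of $\phi$ of norm at most $1/2$.

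All memory blocks are balanced for $\Phi$. Suppose $\gamma(x)<1$, and let $b$ be the leaf given by (M2).

Take the inner product of the $y$-component of the stationarity condition with $y$. Normal vectors contribute a nonnegative amount, so $\mathbb E\langle z_j,y\rangle\le R(C_0+1)$. Comparing the maximizing branch with a branch of zero penalty gives $\mathbb E\langle z_j,y\rangle\ge\mathbb Eq_j-RC_3$. Therefore
$$|\mathbb E\nabla q_j|\le2\sqrt{R(C_0+C_3+1)}\le C_2 .$$

The $t$-component now gives a normal vector within $C_2+1=C_1/10$ of $C_1a_b$. Hence $|t|=\ell$ and $\langle a_b,t\rangle\ge0.99\ell$.

Thus $q_b=0$, and all other penalties are at least $0.0081\ell^2$. By (12), $j=b$ except with negligible probability. So $|\mathbb Ez_j+C_3u_b|\le1$.

The $y$-component then gives a normal vector within $C_0+2=C_3/10$ of $C_3u_b$. Hence $\langle u_b,y\rangle\ge0.99R$, which contradicts (M2). ∎

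### 4.3 The information bound

Choose all keys and all vectors $U$ independently and uniformly. Put $n_0=\lfloor G^2/\Lambda\rfloor$. Consider an algorithm making $Q<2^{-I}Tn_0$ calls. Write $z_b^i$ for the vector $z_b$ of sample $i$.

We run the algorithm against a simulated oracle, which handles a call $(i,x)$ as follows.

1. If $\langle a_b,t\rangle>0.8\ell$, it reveals $z_b^i$. By (11), this concerns at most one leaf.
2. It reveals every key with $\langle u_b,y\rangle>0.8R$.
3. Working upward in the tree, it reveals each $U_k$ whose child has a positive flag at $x$. Flags are computed with unrevealed keys and vectors $U$ replaced by 0.
4. It answers using the same replacements, with the unrevealed branches deleted from the maximum.

**The simulation agrees with the true oracle, except with negligible probability.** A vector $U$ that has not yet been revealed is uniform given the transcript. Its coordinate $\omega$ at the next query, or at the output, is therefore less than 1 except with probability $e^{-m/72}$. Given the keys, an unrevealed $z_b^i$ retains its original law, so (12) applies to it. By a union bound, assume that none of these exceptions occurs.

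An unrevealed key has a flag with zero value and gradient at $x$. For an unrevealed $U_k$, both $\pi_k$ and $S(\omega_k)$ vanish near $x$. Its child's flag is zero at $x$, and so is the gradient of that flag, because flags are nonnegative. Induction up the tree shows that the simulated and true modules have the same values and gradients at $x$.

For an unrevealed branch $b$, we have $q_b-q_0\ge0.01\ell^2$. This is immediate if $q_0=0$. If $q_0>0$, then (11) gives $q_b\ge0.09\ell^2$, while $q_0\le0.01\ell^2$. So branch $b$ lies strictly below branch 0, and deleting it changes nothing.

**Each revealed key costs more than $n_0$ calls.** Fix $b$. Generate the vectors $z_b^i$, in the order they are revealed, from a list $Z_1,Z_2,\dots$ of independent copies given $u_b$.

Suppose $u_b$ is unrevealed and at most $n_0$ entries of the list have been revealed. Then the next query agrees with that of a run in which $u_b$ is never revealed. Up to that point, the queries of the latter run are functions of $Z_1,\dots,Z_{n_0}$ and of randomness independent of $u_b$ and the list.

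Given $Z_1,\dots,Z_{n_0}$, the coordinates of $u_b$ are independent. Let $\bar u$ be their conditional mean, and put $\beta=C_3/G$. If $\Sigma_k$ is the sum of the observed signs in coordinate $k$, Bayes' rule gives
$$\sqrt n\,\bar u_k=-\tanh(\Sigma_k\operatorname{artanh}\beta).$$
The variables $n\bar u_k^2$ are independent and lie in $[0,1]$. Their means are at most $4\beta^2(n_0+n_0^2\beta^2)=o(1)$. Hence $|\bar u|\le0.4$ except with probability $e^{-cn}$.

Conditionally, Hoeffding's inequality gives $\Pr(\langle u_b-\bar u,y\rangle>0.4R)\le e^{-0.08n}$ for each such query. Take a union bound over queries and keys. Except with negligible probability, no key is revealed until more than $n_0$ of its sample vectors have been revealed. So fewer than $2^{-I}T$ keys are revealed.

**Conclusion.** A simulated flag at an internal node is positive only if more than half of that node's vectors $U_k$ have been revealed. Each $U_k$ is revealed only when its child's flag is positive. By induction, revealing all the root's vectors requires at least $(K/2)^I=2^{-I}T$ revealed keys.

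Some root vector therefore remains unrevealed, and it has $\omega_k<1$ at the output $\hat x$. Suppose $\mathcal S(\hat x)\le1/2$, where $\mathcal S$ is computed with modulus $\rho_0$. Then $\hat x^+$ is within distance 1 of $\hat x$, so it has $\omega_k<2$ and $\gamma(\hat x^+)<1$. But $\phi$ has a subgradient of norm at most $1/2$ at $\hat x^+$, contradicting Lemma 9.

Thus $\mathcal S(\hat x)>1/2$ with probability at least $0.8$. Some fixed instance therefore has $\mathbb E\,\mathcal S(\hat x)\ge0.4$.

Finally, replace $F(x,\xi)$ by $9\varepsilon^2\rho_0F(x/(3\varepsilon\rho_0),\xi)$, and rescale the domain accordingly. The modulus becomes 1. The subgradient bound and the initial gap both become $O(1/\Lambda)\le1$. The measure $\mathcal S$ is multiplied by $3\varepsilon$, so its expectation exceeds $\varepsilon$. By (10),
$$Q(d,\varepsilon)\ge2^{-I}Tn_0=\varepsilon^{o(1)}G^4/\ell=\varepsilon^{o(1)}\min\{d^{1/4}\varepsilon^{-7/2},\ \varepsilon^{-4}\}.$$
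This proves (a).

### 4.4 Part (b)

Build the same tree with $\ell=1$, so that $T=\varepsilon^{o(1)}G^2$. Use the sample function
$$F=\Phi+G^2\sum_b\xi_b\,(\lambda_b)_+,\qquad\lambda_b=C_2(\langle a_b,t\rangle-0.9)-C_3\langle u_b,y\rangle,$$
where the $\xi_b$ are independent Bernoulli variables with mean $G^{-2}$.

The added term is convex. We have $\lambda_b<0$ unless $\langle a_b,t\rangle>0.8$, so at most one summand is active. Hence $\mathbb E|g|^2=O(G^2)$.

Lemma 9 still holds. The $t$-subgradients of the expected added term have norm at most $C_2$, which again forces $\langle a_b,t\rangle\ge0.99$. There $\lambda_b>0$, so the $y$-gradient of that term is exactly $-C_3u_b$, and the same contradiction follows.

In step 1 of the simulation, reveal $\xi_b^i$, and also reveal $u_b$ if $\xi_b^i=1$. The key argument above, with no observations and $\bar u=0$, shows that step 2 reveals a new key with negligible probability. Step 1 reveals at most $Q/G^2$ keys in expectation.

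If $Q\le2^{-I}TG^2/10$, Markov's inequality shows that fewer than $2^{-I}T$ keys are revealed with probability at least $0.9-o(1)$. The conclusion and the rescaling are unchanged, and give $Q(d,\varepsilon)\ge\varepsilon^{-4+o(1)}$. ∎

**Remark.** The Nesterov (Huber) smoothing of $(\cdot)_+$ vanishes on $(-\infty,0]$ for every smoothing parameter. The proof of (b) therefore also applies when the oracle returns smoothed sample gradients, as in [1], with the parameter chosen freely at each call.
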